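\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}

\title{A Short Proof for Linear-Size Hopsets,\\ with a Smaller Hopbound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$(\beta,\eps)$-hopset} of a weighted undirected graph is a set of extra edges that shortens no distance, and gives every pair of vertices a path with at most $\beta$ edges and stretch at most $1+\eps$. Elkin and Neiman, and independently Huang and Pettie, showed that the emulators of Thorup and Zwick yield very sparse hopsets. In its strongest known form, their theorem provides $O(n^{1+1/(2^{k+1}-1)})$ edges and hopbound $\beta=O(k/\eps)^k$, for all $\eps$ simultaneously.

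We give a simpler proof. It counts hops and stretch together, and its one induction either jumps over a shortest path or trims one of its ends. The parameters are handled by Pascal's rule. The same proof improves the hopbound to $O(1/\eps)^k$. In particular, there are linear-size hopsets whose hopbound is polylogarithmic for every fixed $\eps>0$.
\end{abstract}

\section{Introduction}

\subsection{Hopsets}

Let $G=(V,E)$ be a weighted undirected graph on $n$ vertices, and let $H$ be a set of edges on $V$, where $(u,v)\in H$ has weight $d_G(u,v)$. Write $d^{(\beta)}_{G\cup H}(x,y)$ for the least length of an $x$--$y$ path in $G\cup H$ that has at most $\beta$ edges, or \emph{hops}. The set $H$ is a \emph{$(\beta,\eps)$-hopset} if $d^{(\beta)}_{G\cup H}(x,y)\le(1+\eps)\,d_G(x,y)$ for all $x,y\in V$, and $\beta$ is its \emph{hopbound}.

Cohen \cite{C00} introduced hopsets for the parallel computation of shortest paths. Hopsets with $n^{1+1/\kappa}\cdot\mathrm{polylog}(n)$ edges and a hopbound independent of $n$ were first built in \cite{EN16}. Elkin and Neiman \cite{EN17} then reached linear size, by analyzing the emulator of Thorup and Zwick \cite{TZ06} on weighted graphs. Their main theorem \cite[Theorem 2]{EN17} states that for every $k\ge1$ there is a set of $O(n^{1+1/(2^k-1)})$ edges that is an $(O(k/\eps)^k,\eps)$-hopset for every $0<\eps<1$. Independently, Huang and Pettie \cite{HP19} obtained this hopbound with only $O(n^{1+1/(2^{k+1}-1)})$ edges. Abboud, Bodwin and Pettie \cite{ABP18} showed that at the latter size, for fixed $k$, the exponent of $1/\eps$ is optimal. For more background see the survey \cite{EN20} and the recent account in \cite{AFG26}.

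In this paper we give a short, self-contained proof of both upper bounds. We show that \emph{for every $k\ge 1$ there is a set of at most $4n^{1+1/(2^{k+1}-1)}$ edges that is an $(O(1/\eps)^k,\eps)$-hopset for every $0<\eps<1$} (Theorem~\ref{thm:main}). This also saves a factor of $k^k$ in the hopbound; see Table~\ref{tab:comparison}. For linear size and fixed $\eps$, the hopbound drops from $(\log n)^{\log\log\log n+O(1)}$ to $(\log n)^{O(1)}$. To our knowledge, comparable hopbounds were previously known only for stretch greater than $3$ \cite{EGN19,BP20,NS22}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Reference & Size & Hopbound\\
\hline
\cite[Theorem 1]{EN17} & $O(k\cdot n^{1+\nu})$ & $O(k/\eps)^{k}$\\
\cite[Theorem 2]{EN17} & $O(n^{1+\nu})$ & $O(k/\eps)^{k+1}$\\
\cite{HP19} & $O(n^{1+\nu})$ & $O(k/\eps)^{k}$\\
\hline
\textbf{This paper} & $4n^{1+\nu}$ & $O(1/\eps)^{k}$\\
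\hline
\end{tabular}
\caption{Hopsets that serve all $0<\eps<1$ at once, with $\nu=1/(2^{k+1}-1)$. The index $k$ of \cite{EN17} is shifted by one.}
\label{tab:comparison}
\end{table}

\subsection{Technical Overview}

The construction is that of \cite{TZ06}, and is based on a hierarchy $V=A_0\supseteq\dots\supseteq A_{k+1}=\emptyset$. As in \cite{P09,EN17,HP19}, the number of edges decays geometrically with the level; like \cite{NS22}, we achieve this by halving the sampling rates. We sample sets of fixed size, so no level and no range of $k$ needs separate treatment.

The simplest analyses we know are those of \cite{EN17,HP19} (see also \cite{EN20}), which both adapt \cite{TZ06}. They prove by induction on $i$ that from $x$ one can cheaply reach either the target $y$ or a vertex of $A_{i+1}$. The inductive step partitions a shortest path into about $k/\eps$ segments, and locates the first and the last segment that fail. It then builds a path in each of three cases, and bounds the length and the number of hops of each path separately. Neiman and Shabat \cite{NS22} give a different analysis, by successive jumps along the path, for larger stretch. For stretch $1+\eps$ they refer to \cite{EN17,HP19}.

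From \cite{TZ06,EN17,HP19} we keep the two alternatives, the detour through two vertices of $A_i$, and the device of cutting off a maximal short subpath together with one more edge. We make two changes.

First, we charge one unit for each hop. This is the standard Lagrangian relaxation of a hop constraint (used, e.g., in \cite{HHZ21}). It replaces hop-bounded distances by a true metric. A single number, the \emph{excess}, then records the hops, the additive error and both alternatives.

Second, we never partition the path, and look only at its two ends. If both are close to $A_i$, we jump from one to the other. If one is far from $A_i$, then level $i-1$ must succeed there, so we trim that end and recurse. Advancing along the path piece by piece is familiar from \cite{B09,HKN16,NS22}. Here, however, the pieces get shorter as the remaining path does, following a column of Pascal's triangle. With $m\approx k/\eps$, this gives a hopbound of about $\binom mk\le m^k/k!$, where segments of equal length give $m^k$.

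\subsection{Organization}

The whole proof is in Section~\ref{sec:hop}. We first construct the hopset and bound its size, and then bound its stretch and hopbound in Section~\ref{sec:stretch}.

\section{Linear Size Hopsets}\label{sec:hop}

Write $d=d_G$, and assume that $G$ is connected and has positive weights.\footnote{Components can be treated separately. To allow zero weights, add $\eta>0$ to every weight, and let $\eta\to0$ along a sequence on which the resulting edge set $H$ is the same.}
Fix an integer $k\ge1$, and set
\[
\nu=\frac1{2^{k+1}-1}~,\qquad N_i=2^{-i}\cdot n^{1-(2^i-1)\nu}~.
\]
Let $A_0=V$, and for $0\le i\le k$ let $A_{i+1}$ be a uniformly random subset of $A_i$ of size $\lfloor N_{i+1}\rfloor$. Since $N_{k+1}<1$, the set $A_{k+1}$ is empty.

For each $0\le i\le k$ and $a\in A_i$, list the vertices of $A_i$ by increasing distance from $a$, breaking ties by a fixed order on $V$. Join $a$ to every other vertex on its list up to and including the first vertex of $A_{i+1}$, or to all of them if $A_{i+1}=\emptyset$. Let $H$ be the set of all these edges, each weighted by the distance between its ends.

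For $a,b\in A_i$, consider the first vertex $z$ on the list of $a$ that belongs to $\{b\}\cup A_{i+1}$. It witnesses the only property of $H$ that the stretch analysis needs:
\begin{equation}\label{eq:prop}
\text{some $z\in\{b\}\cup A_{i+1}$ with $d(a,z)\le d(a,b)$ is equal to $a$ or adjacent to $a$ in $H$.}
\end{equation}

\begin{claim}\label{claim:size}
$\mathbb{E}[|H|]\le 4n^{1+\nu}$.
\end{claim}
\begin{proof}
Condition on $A_i$. The vertices of $A_{i+1}$ cut the list of any $a\in A_i$ into $|A_{i+1}|+1$ possibly empty gaps, which by symmetry have the same expected size. The number of edges that $a$ adds is at most the size of the first gap. So the expected number of edges added at level $i$ is at most
\[
\frac{|A_i|^2}{|A_{i+1}|+1}\le\frac{N_i^2}{N_{i+1}}=2^{1-i}\cdot n^{1+\nu}~.
\]
Summing over $i$ proves the claim.
\end{proof}

\subsection{Stretch and Hopbound}\label{sec:stretch}

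The \emph{cost} of a path in $G\cup H$ is its length plus its number of edges. Let $c(x,y)$ be the least cost of an $x$--$y$ path. Then $c$ is a metric, and $c\ge d$. Write $c(x,S)=\min_{z\in S}c(x,z)$, with $c(x,\emptyset)=\infty$. For $0\le i\le k$ define the \emph{excess}
\[
\Delta_i(x,y)=c\big(x,\{y\}\cup A_{i+1}\big)-d(x,y)~.
\]

\begin{claim}\label{claim:rules}
For all $0\le i\le k$ and $x,y\in V$:
\begin{enumerate}
\item[(a)] $\Delta_i(x,y)\le 2c(x,A_i)+2c(y,A_i)+1$.
\item[(b)] $\Delta_i(x,y)\le\Delta_i(x,v)+\Delta_i(v,y)$ for every $v$ on a shortest $x$--$y$ path in $G$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) We may assume $A_i\ne\emptyset$. Let $a,b\in A_i$ attain $c(x,A_i)$ and $c(y,A_i)$, and take $z$ from \eqref{eq:prop}. Then
$c(a,z)\le d(a,b)+1\le c(x,a)+d(x,y)+c(y,b)+1$.
Walk from $x$ to $a$ to $z$, and if $z=b$ continue to $y$. This walk ends in $\{y\}\cup A_{i+1}$, and costs at most $d(x,y)+2c(x,a)+2c(y,b)+1$.

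(b) Take a cheapest path from $x$ to $\{v\}\cup A_{i+1}$. If it ends at $v$, continue along a cheapest path to $\{y\}\cup A_{i+1}$. Now subtract $d(x,y)=d(x,v)+d(v,y)$ from the total cost.
\end{proof}

For integers $i,m\ge0$, let $T_i(m)=\sum_{t=0}^{i}4^{i+1-t}\binom mt$. For $i,m\ge1$ we have
\begin{equation}\label{eq:T}
T_i(m)=T_i(m-1)+T_{i-1}(m-1)\qquad\text{and}\qquad
T_i(m)\ge 4\left[\tbinom{m-1}{i}+T_{i-1}(m-1)\right].
\end{equation}
The first relation is Pascal's rule, and the right-hand side of the second is exactly $T_i(m-1)$.

\begin{lemma}\label{lem:main}
Let $0\le i\le k$ and $m\ge0$. If $d(x,y)\le\binom m{i+1}$, then $\Delta_i(x,y)\le T_i(m)-1$.
\end{lemma}
\begin{proof}
We use induction on $m$. If $m=0$ then $x=y$ and the excess is $0$. If $i=0$ then the excess is at most $1$ by Claim~\ref{claim:rules}(a), as $A_0=V$. So let $i,m\ge1$, and put $\ell=\binom{m-1}{i}$ and $T=T_{i-1}(m-1)$.

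\smallskip\noindent\emph{Jump.} If both $c(x,A_i)$ and $c(y,A_i)$ are at most $\ell+T-1$, then Claim~\ref{claim:rules}(a) and \eqref{eq:T} give $\Delta_i(x,y)\le4(\ell+T)-3\le T_i(m)-1$.

\smallskip\noindent\emph{Trim.} Suppose $c(x,A_i)>\ell+T-1$. On a shortest path from $x$ to $y$ in $G$, let $u$ be the last vertex with $d(x,u)\le\ell$, and let $v$ be the next vertex ($v=y$ if $u=y$). By the induction hypothesis at level $i-1$,
\[
c\big(x,\{u\}\cup A_i\big)\le d(x,u)+T-1<c(x,A_i)~,
\]
so this minimum is attained at $u$. One more hop gives $c(x,v)\le d(x,v)+T$. Moreover, either $v=y$ or $d(x,v)>\ell$, so $d(v,y)\le\binom m{i+1}-\ell=\binom{m-1}{i+1}$. By Claim~\ref{claim:rules}(b), the induction hypothesis at level $i$, and \eqref{eq:T},
\[
\Delta_i(x,y)\le\Delta_i(x,v)+\Delta_i(v,y)\le T+T_i(m-1)-1=T_i(m)-1~.
\]
If instead $c(y,A_i)>\ell+T-1$, trimming from $y$ gives $v$ with $c(v,y)\le d(v,y)+T$ and $d(x,v)\le\binom{m-1}{i+1}$. The last display then holds with its two summands bounded in the opposite order.
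\end{proof}

Now fix $0<\eps<1$, and let $m=k+\lceil 8(k+1)/\eps\rceil\le18k/\eps$. For $0\le t\le k$ we have $\binom mt=\frac{t+1}{m-t}\binom m{t+1}\le\frac\eps8\binom m{t+1}$. Hence each term of $T_k(m)$ is at most half of the next one, and
\[
T_k(m)\le8\binom mk\le\eps\binom m{k+1}~.
\]
Given $x\ne y$, scale all the weights of $G$ and $H$ so that $d(x,y)=\binom m{k+1}$; this preserves \eqref{eq:prop}. Since $A_{k+1}=\emptyset$, Lemma~\ref{lem:main} with $i=k$ gives an $x$--$y$ path in $G\cup H$ whose length $w$ and number of hops $h$ satisfy
\[
w+h\le d(x,y)+T_k(m)~.
\]
Thus $w\le(1+\eps)\,d(x,y)$. As $w\ge d(x,y)$, we also get $h\le8\binom mk\le8(em/k)^k\le8(50/\eps)^k$. This holds for every outcome of the sampling, and by Claim~\ref{claim:size} some outcome has $|H|\le4n^{1+\nu}$. We have proved the following.

\begin{theorem}\label{thm:main}
Let $G$ be a weighted undirected graph with $n$ vertices, and let $k\ge1$ be an integer. There is a set $H$ of at most $4n^{1+1/(2^{k+1}-1)}$ edges such that, for every $0<\eps<1$, $H$ is a $(\beta,\eps)$-hopset of $G$ with $\beta=8\,(50/\eps)^k$.
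\end{theorem}

For $n\ge4$, the choice $k=\lfloor\log\log n\rfloor$ (logarithms are to base $2$) gives $2^{k+1}-1\ge(\log n)/2$, and hence $n^\nu\le4$.

\begin{corollary}
Every weighted undirected graph with $n\ge4$ vertices has a set of at most $16n$ edges that, for every $0<\eps<1$, is a $(\beta,\eps)$-hopset with $\beta=8\,(\log n)^{\log(50/\eps)}$.
\end{corollary}

\begin{remark}
Section~\ref{sec:stretch} uses only \eqref{eq:prop}, $A_0=V$ and $A_{k+1}=\emptyset$. So the new hopbound also holds for the hopsets of \cite{HP19} and \cite[Section 2]{EN17} as they stand, with $k$ the index of the last level. This includes the output of the sequential algorithm of \cite{EN17}. The parallel and distributed constructions of \cite{EN17} work with approximate distances, and we make no claim about them.
\end{remark}

\end{document}
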